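\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{expl}[defi]{Example}
\theoremstyle{plain}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lmm}[defi]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\HG}{\mathrm{HG}}
\newcommand{\Emb}{\mathrm{Emb}}
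\newcommand{\Ebar}{\overline{\mathrm{Emb}}}
\newcommand{\lin}{\mathrm{lin}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\tofib}{tofib}

\title{Hairy graph spectra and the orthogonal derivatives of embedding spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We compute all the orthogonal derivatives of the space of embeddings modulo immersions of a compact manifold $M$ in an arbitrary manifold $N$.
The $j$-th derivative is an explicit spectrum assembled from connected hairy graphs of complexity $j$, with hairs attached to $M$ and edges mapped to $N$.
In codimension at least three, this presents the embedding space, integrally, as a convergent tower of principal fibrations whose fibers are infinite loop spaces of hairy graph spectra.
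For string links, these spectra lift the colored hairy graph complexes to the sphere spectrum.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $M\subset N$ be smooth manifolds of dimensions $m$ and $n$, and let $\Ebar(M,N)$ be the homotopy fiber of the map from embeddings to immersions.
In degrees below $2n-3m-3$, the work of Haefliger~\cite{Hae} and Dax~\cite{Dax} identifies this space with the infinite loop space of a bordism spectrum that records double points.
One would like a description of the same kind in all degrees.

Embedding calculus~\cite{W99,GW,GK} provides a convergent tower when $n-m\ge3$.
However, its layers involve the unstable homotopy types of configuration spaces, and much of their homotopy cancels.
Over $\Q$ and for Euclidean targets, what survives is the homology of a hairy graph complex.
This was proved for long embeddings by Arone--Turchin~\cite{AT} in large codimension and by Fresse--Turchin--Willwacher~\cite{FTW17} in codimension at least three.
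Campos--Ducoulombier--Idrissi~\cite{CDI} built resolutions of operadic bimodules in order to treat string links in the same way.
The rational answer for string links, obtained in large codimension in~\cite{ST}, is now part of the general results of~\cite{FTW20}.

All these computations rest on the rational formality of the little disks operads, and they lose all torsion.
Away from characteristic zero, there are $p$-local results for long knots in a range of degrees~\cite{BH}, and the lowest homotopy group of each layer of the embedding tower for arcs is known to be a group of trees~\cite{Kos}.

Our goal is to show that hairy graphs govern embedding spaces over the sphere spectrum, for every target.
The appropriate framework is Weiss' orthogonal calculus~\cite{W95}, applied to $V\mapsto\Ebar(M,N\times V)$.
Arone~\cite{Aro} computed the derivatives of the \emph{suspension spectrum} of this functor in terms of partitions, or equivalently forests.
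The expectation that the derivatives of the functor itself should be described by connected graphs is also due to him.
To our knowledge, no such description has been established beyond the first derivative, which is the Haefliger--Dax spectrum.
We establish it for all derivatives.

\subsection{Summary of results}

Throughout, $N$ is a smooth manifold of dimension $n\ge3$, and $\iota:M\subset N$ is a compact neat submanifold whose components have dimension at most $m$, where $1\le m<n$.
Embeddings and immersions are fixed near $\partial M$, which may be empty.
For an inner product space $V$, we set
\[ \cE_M(V)=\Ebar(M,N\times V), \]
the homotopy fiber being taken at $\iota$.

\paragraph{Graphs}
A \emph{based graph} $\Gamma$ is a finite connected graph with a base vertex, whose other vertices have valence at least three.
The half-edges at the base vertex are its \emph{hairs}.
We call $\Gamma$ a \emph{hairy graph} if the complement of the base vertex is connected.
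Cutting it open at that vertex gives the usual picture $\widehat\Gamma$ of a connected graph with legs.
Its \emph{complexity} is the dimension of $H^1(\Gamma)=H^1(\Gamma;\R)$.
Hairy graphs of complexity $j$ and edge collapses form a category $\sH_j$.

Given a point of $M$ for each hair, consider the space of maps $f:\widehat\Gamma\to N$ that send the ends of the hairs to these points.
It carries the vector bundle with fibers $H^1(\widehat\Gamma,\text{ends};f^*TN)$.
The resulting Thom spectra form a family over a power of $M$.
Let $\cS_M(\Gamma)$ be its spectrum of sections that vanish when a hair lies on $\partial M$.
Let $\Fr(\Gamma)$ be the space of bases of $H^1(\Gamma)$.

Finally, for a contravariant functor $\cS$ from $\sH_j$ to spectra, let $\int_{\sH_j}\cS$ be its compactly supported cohomology over the moduli space of metric graphs.
This is the graph complex with coefficients in $\cS$.
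Precise definitions are given in Section~\ref{sec:graphs}.

\paragraph{The derivatives}
Our main result holds in every codimension.

\begin{thmintro}\label{thmA}
For every $j\ge1$, the $j$-th orthogonal derivative of $\cE_M$ is given, as a spectrum with an action of $O(j)$, by
\[ \Theta^{(j)}\cE_M\simeq\int_{\sH_j}\cS_M\wedge\Fr_+ . \]
\end{thmintro}

We call the homotopy orbits $\HG_j=\bigl(\int_{\sH_j}\cS_M\wedge\Fr_+\bigr)_{hO(j)}$ the \emph{$j$-th hairy graph spectrum} of $M\subset N$.
It depends only on the homotopy type of the diagram $\partial M\to M\to N$ and on the vector bundle $TN$.

\paragraph{The tower}
Evaluating the orthogonal tower at $V=0$ gives the following statement, in which $d_j=j(n-m-2)-m+1$.

\begin{thmintro}\label{thmB}
There is a tower of spaces $\dots\to X_2\to X_1\to X_0\simeq*$ under $\Ebar(M,N)$, with fiber sequences $X_j\to X_{j-1}\to\Omega^\infty\Sigma\HG_j$ and the following properties.
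\begin{enumerate}[label={(\alph*)},nosep]
\item The spectrum $\HG_j$ is $(d_j-1)$-connected.
It has a finite filtration by number of edges, whose quotients are wedges of the spectra $\Map\bigl(S^{E(\Gamma)},\cS_M(\Gamma)\bigr)_{h\Aut(\Gamma)}$, one for each isomorphism class in $\sH_j$.
\item The limit of the tower is the limit of the embedding calculus tower of $\Ebar(M,N)$.
\item If $n-m\ge3$, then $\Ebar(M,N)\to X_j$ is $d_{j+1}$-connected, so that $\Ebar(M,N)\simeq\lim_jX_j$.
\end{enumerate}
\end{thmintro}

The case $j=1$ of (c) is the Haefliger--Dax theorem.
Parts (a) and (b) also apply to classical knots and links.

\paragraph{String links}
Let $M=D^{m_1}\sqcup\dots\sqcup D^{m_k}\subset N=D^n$, with all $m_i\ge1$.
Color each hair $h$ of a hairy graph by an index $c(h)\in\{1,\dots,k\}$.
The automorphism group of the colored graph acts on the virtual vector space
\[ \xi_\Gamma=\R^n\otimes H^1(\Gamma)-\R^{E(\Gamma)}-\bigoplus\nolimits_h\R^{m_{c(h)}}. \]
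An \emph{orientation} of the colored graph is an orientation of $\xi_\Gamma$.

\begin{thmintro}\label{thmC}
For string links, the following holds.
\begin{enumerate}[label={(\alph*)},nosep]
\item The filtration quotients of $\HG_j$ are wedges of the Thom spectra $B\Aut(\Gamma)^{\xi_\Gamma}$, one for each colored hairy graph of complexity $j$.
\item The group $\pi_*\HG_j\otimes\Q$ is the homology of the colored hairy graph complex in complexity $j$.
\item If all $m_i$ are equal to $m\ge2$, then $\pi_{d_j}\HG_j$ is the abelian group generated by the oriented colored unitrivalent trees with $j+1$ leaves, modulo orientation reversal and the IHX relation.
\end{enumerate}
\end{thmintro}

We determine the layers of the tower, but not its $k$-invariants.
In particular, the rational collapse of its spectral sequence for string links in codimension at least three remains a consequence of~\cite{FTW20}, and is not reproved here.

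\paragraph{Method}
Section~\ref{sec:chain} recovers the derivatives of a functor from those of the suspension spectra of its iterated loop spaces.
The formula is modeled on the role of topological Andr\'e--Quillen homology in the work of Kuhn~\cite{Kuhn} and Behrens--Rezk~\cite{BR}.
Section~\ref{sec:discs} computes these stable derivatives when $M$ is a union of disks, following Arone's use of partitions.
It then trades partitions for arbitrary graphs, by means of two lemmas from Section~\ref{sec:graphs}.
One is a spectral form of the acyclicity argument for Kontsevich's graph model~\cite{Kon,LV}.
The other compares metric forests with electrical networks.
Looping then singles out the connected graphs, whose rational counterparts are the internally connected graphs of \v{S}evera--Willwacher~\cite{SW}.
Section~\ref{sec:global} passes from disks to manifolds.

\paragraph{Notations and conventions}
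Limits, colimits and fibers are homotopical, and naturality is meant in the $\infty$-categorical sense.
We write $Y^+$ for a one-point compactification, and $S^E=(\R^E)^+$.
For a pair of spaces, $\Sigma^\infty(X,X')$ is the cofiber of $\Sigma^\infty_+X'\to\Sigma^\infty_+X$.
A full subcategory is \emph{convex} if morphisms between its objects only factor through its objects.
Restriction identifies diagrams of spectra vanishing outside a convex subcategory with diagrams on that subcategory.
The inverse is called \emph{extension by zero}.

\section{Recollections on the calculus of functors}

In this section, we state the results of orthogonal, homotopy and embedding calculus that we use.

\subsection{Orthogonal calculus}

We consider continuous functors $F$ from finite-dimensional inner product spaces to pointed spaces or to spectra.
Weiss~\cite{W95} constructs universal polynomial approximations $F\to T_jF$ of degree at most $j$, and spectra $\Theta^{(j)}F$ with an action of $O(j)$.
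Our space-valued functors all satisfy $T_0F\simeq*$.

\begin{enumerate}[label={(O\arabic*)}]
\item The fiber of $T_jF\to T_{j-1}F$ is $(\Theta^{(j)}F\wedge S^{V\otimes\R^j})_{hO(j)}$, or its infinite loop space, and the fibration is principal.
This identifies homogeneous functors of degree $j$ with spectra with an action of $O(j)$.
\item Both $T_j$ and $\Theta^{(j)}$ preserve finite limits.
Moreover, $\Theta^{(j)}$ preserves colimits of spectrum-valued functors, and $\Theta^{(j)}\Omega^\infty\simeq\Theta^{(j)}$.
Polynomial functors of degree at most $j$ are closed under all limits.
These limits are preserved by $\Theta^{(j)}$, since taking the $j$-th layer is right adjoint to the inclusion of homogeneous functors.
\item Say that $F\to G$ is an \emph{approximation of order $j$} if there is a constant $c$ such that it is $((j+1)\dim V-c)$-connected for all large $V$.
Such a map induces an equivalence on $T_j$ (see the erratum to~\cite{W95}).
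\end{enumerate}

We call $F$ \emph{approximable} if $F\to T_jF$ is an approximation of order $j$ for every $j$.
If $H$ is a vector space of dimension $j$ with space of bases $\Fr(H)$, and $D$ is a spectrum, then $V\mapsto D\wedge S^{V\otimes H}$ is homogeneous of degree $j$.
Its derivative is $D\wedge\Fr(H)_+$, naturally in $D$ and in linear isomorphisms of $H$.

We also need the Goodwillie tower of the identity~\cite{Goo}.
If $Y$ is a $\kappa$-connected pointed space with $\kappa\ge1$, then $Y\to P_rY$ is $((r+1)\kappa+1)$-connected.
One has $P_1Y=\Omega^\infty\Sigma^\infty Y$, and $P_rY\to P_{r-1}Y$ is a principal fibration with fiber $\Omega^\infty\mathbb{D}_rY$.
Here $\mathbb{D}_rY=(\partial_r\wedge Y^{\wedge r})_{h\Sigma_r}$ for a certain spectrum $\partial_r$.

\subsection{Embedding calculus}

Let $\cU$ be the poset of compact codimension zero submanifolds of $M$ that are disjoint unions of a collar of $\partial M$ and finitely many disks.
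Let $\cU_k$ be the subposet of those with at most $k$ disks.
For $U\in\cU$, define $\cE_U$ in the same way as $\cE_M$.
The embedding calculus tower is $\lim_{\cU_k}\cE_U$, with limit $\lim_{\cU}\cE_U$.

\begin{enumerate}[label={(E\arabic*)}]
\item If $k\ge2$ and $n+\dim V-m\ge3$, then $\cE_M(V)\to\lim_{\cU_k}\cE_U(V)$ is $(k(n+\dim V-m-2)-m+1)$-connected~\cite{GW,GK}.
\item There is a constant $b=b(k,m)$ such that a $c$-connected map of isotopy invariant diagrams on $\cU_k$ induces a $(c-b)$-connected map on limits.
This follows from the description of the layers as section spaces over finite-dimensional bases~\cite{W99}.
\item For every $i\ge0$, one has $\colim_{\cU}U^i\simeq M^i$.
Indeed, the $U$ that are neighborhoods of a given finite set form a cofiltered poset, so~\cite[Theorem~A.3.1]{HA} applies.
\end{enumerate}

\section{Inventory of categories of graphs}\label{sec:graphs}

In this section, we define graph cohomology with coefficients in a diagram of spectra.
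We show that graphs with cycles do not contribute to it when the coefficients are locally constant, and we compare forests with networks.
We then introduce the coefficients attached to $M\subset N$.

\subsection{Graphs and graph cohomology}

\begin{defi}
Let $A$ be a finite set.
An \emph{$A$-graph} is a finite graph $G$ whose set of vertices contains $A$, such that every component meets $A$ and every other vertex, called \emph{internal}, has valence at least three.
Loops and multiple edges are allowed.
The \emph{rank} of $G$ is $\dim H^1(G,A;\R)$.
A set of edges is \emph{collapsible} if it contains no cycle of $G/A$.
The category $\sG_j(A)$ consists of the $A$-graphs of rank $j$.
Its morphisms are collapses of collapsible sets followed by isomorphisms fixing $A$.
\end{defi}

The \emph{type} of $G$ is the partition of $A$ given by its components.
It is preserved by morphisms.
For a partition $\lambda$ of $A$, let $H(\lambda)$ be the quotient of $\R^A$ by the functions that are constant on blocks, and call its dimension the \emph{rank} of $\lambda$.
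An $A$-graph is a forest exactly when it has the same rank as its type $\lambda$.
In that case $H^1(G,A;\R)=H(\lambda)$.

Based graphs are the objects of $\sG_j(*)$, for $j\ge1$.
The \emph{pieces} of a based graph $\Gamma$ are the components of the complement of the base vertex.
We write $h(\Gamma)$ and $p(\Gamma)$ for the sets of hairs and of pieces.
Cutting $\Gamma$ open gives an $h(\Gamma)$-graph $\widehat\Gamma$.

A morphism $\Gamma\to\Gamma'$ induces surjections $p(\Gamma')\to p(\Gamma)$ and $h(\Gamma')\to h(\Gamma)$.
The latter sends a new hair to the collapsed hair through which it reaches the base vertex.
The graphs with one piece thus form a convex subcategory $\sH_j\subset\sG_j(*)$.
Counting half-edges, and using that $\widehat\Gamma$ is connected, we find that
\begin{equation}\label{eq:count}
|E(\Gamma)|\le3j-|h(\Gamma)|\quad\text{and}\quad|h(\Gamma)|\le j+1\qquad\text{for }\Gamma\in\sH_j.
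\end{equation}

\begin{lmm}\label{lem:faithful}
The automorphism group of a based graph $\Gamma$ acts freely on $\Fr(\Gamma)$.
\end{lmm}

\begin{proof}
Suppose that an automorphism acts trivially on $H^1(\Gamma)$.
By the Lefschetz formula, its fixed set has the same Euler characteristic as $\Gamma$.
After subdividing the flipped edges, the complement of the fixed set consists of $e$ open edges and $v$ vertices of valence at least three.
Thus $v=e$ and $3v\le2e$, so this complement is empty.
\end{proof}

\begin{defi}
For an $A$-graph $G$, let $\square_G$ be the pointed space obtained from the cube $[0,\infty]^{E(G)}$ of edge lengths by collapsing the points where some length is infinite or where the edges of length zero are not collapsible.
Giving length zero to collapsed edges makes $\square$ a contravariant functor on $\sG_j(A)$.
For a contravariant functor $\cS$ from $\sG_j(A)$ to spectra, we define
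\[ \int_{\sG_j(A)}\cS=\Map(\square,\cS), \]
the derived spectrum of natural transformations.
For a convex subcategory $\sC$, we define $\int_\sC\cS$ by extending $\cS|_\sC$ by zero.
\end{defi}

This construction preserves limits in $\cS$.
If $\sC'\subset\sC$ is closed under collapses, there is a fiber sequence $\int_{\sC\setminus\sC'}\to\int_\sC\to\int_{\sC'}$.

Filter $\square$ by the number of nonzero lengths.
The quotients are wedges of the functors $\sG_j(A)(-,G)_+\wedge_{\Aut(G)}S^{E(G)}$, where $\Aut(G)$ acts freely on the set of morphisms.
Hence $\int_\sC\cS$ has a finite filtration whose quotients are products of the spectra
\begin{equation}\label{eq:cells}
\Map\bigl(S^{E(G)},\cS(G)\bigr)^{h\Aut(G)},\qquad[G]\in\sC/{\cong}.
\end{equation}

An $A$-graph is the same thing as a based graph together with a map from its hairs to $A$, and these labelings push forward along morphisms.
Consequently,
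\begin{equation}\label{eq:labels}
\int_{\sG_j(A)}\cS\simeq\int_{\sG_j(*)}\Bigl(\Gamma\mapsto\prod_{y:h(\Gamma)\to A}\cS(\Gamma,y)\Bigr).
\end{equation}

\subsection{Graphs with cycles}

\begin{lmm}\label{lem:cycles}
Let $\cS$ be a contravariant functor on $\sG_j(A)$ that sends all morphisms to equivalences and vanishes on forests.
Then $\int_{\sG_j(A)}\cS\simeq0$.
\end{lmm}

\begin{proof}
We argue by induction on $|A|$, for all $j$ at once.
If $A$ is empty, the only graph is the empty forest.
Otherwise, choose $x\in A$ and divide the graphs into three classes:
\begin{enumerate}[label={(\roman*)},nosep]
\item $x$ is isolated;
\item $x$ is univalent and its neighbor $y$ belongs to $A$;
\item $x$ has valence at least two, or it is univalent with an internal neighbor.
\end{enumerate}
The first two classes are closed under collapses.
The first is $\sG_j(A\setminus x)$.
The second is a disjoint union of copies of $\sG_{j-1}(A\setminus x)$ indexed by $y$, and the edge $xy$ contributes a smash factor $S^1$ to $\square$.
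Both contribute zero, by induction.

The graphs of the third class come in pairs $G^+\to G$.
Here $x$ has valence at least two in $G$, and $G^+$ is obtained by pulling $x$ out along a new edge.
The two graphs have the same automorphism group.
Any other nontrivial collapse of $G$ or $G^+$ either leaves the third class or lands in a pair with fewer edges.
We may therefore filter by $|E(G)|$.
The contribution of a pair is then the spectrum of homotopy fixed points of $\Aut(G)$ on the fiber of
\[ \Map(S^{E(G)},\cS(G))\longrightarrow\Map(S^{E(G)},\cS(G^+)). \]
This map is an equivalence.
\end{proof}

\subsection{Forests and networks}

Let $\lambda$ be a partition of $A$.
Forests of type $\lambda$ have no automorphisms.
The colimit of $\square$ over them is the one-point compactification $\cF_\lambda^+$ of the space $\cF_\lambda$ of metric forests of type $\lambda$.
The graph cohomology over these forests of a constant functor $D$ is therefore $\Map(\cF^+_\lambda,D)$.

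\begin{defi}
A \emph{network} on $A$ is a family of conductances $c_{ab}\in[0,\infty)$, indexed by the two-element subsets of $A$.
We let $\cN_\lambda$ be the space of networks for which the graph of nonzero conductances has $\lambda$ as its partition into components.
\end{defi}

Given a metric forest of type $\lambda$ and $u\in\R^A$, let $Q(u)$ be the minimum of the energy $\sum_e(d\tilde u(e))^2/\ell_e$ over all extensions $\tilde u$ of $u$ to the internal vertices.
By the maximum principle, $Q(u)=\sum c_{ab}(u_a-u_b)^2$ for a unique network $c\in\cN_\lambda$.
This is the classical Kron reduction, which we denote by $K:\cF_\lambda\to\cN_\lambda$.

The form $Q$ on $H(\lambda)$ is dual to the form $\sum\ell_ez_e^2$ on $H_1(G,A;\R)$.
Hence $K$ is continuous, also when edges collapse.
The dual form evaluated on the path between two vertices of $A$ is the length of that path.
On a compact subset of $\cN_\lambda$, these lengths are bounded above and away from zero.
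Since every edge lies on such a path, $K$ is proper.

\begin{lmm}\label{lem:kron}
The map $K:\cF_\lambda^+\to\cN_\lambda^+$ is a stable equivalence.
\end{lmm}

\begin{proof}
We argue by induction on $|A|$.
Choose $x\in A$, and let $\lambda'$ be the restriction of $\lambda$ to $A\setminus x$.
If $x$ is a singleton of $\lambda$, there is nothing to prove.
Otherwise, both spaces contain a closed subspace where $x$ is attached by a single edge to a single vertex $y\in A$.
These subspaces are disjoint unions, over the other elements $y$ of the block of $x$, of copies of $\cF_{\lambda'}\times(0,\infty)$ and $\cN_{\lambda'}\times(0,\infty)$ respectively.
On them, $K$ is the product of the Kron reduction for $\lambda'$ with $\ell\mapsto1/\ell$.

It remains to see that the compactified complements are stably trivial.
For forests, this is the argument given for class (iii) in Lemma~\ref{lem:cycles}.
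For networks, filter the complement according to the set of neighbors of $x$, which has at least two elements $y$ and $z$.
The conductance $c_{yz}$ does not affect the partition into components.
Each stratum is thus a product with $[0,\infty)$, and its compactification is contractible.
\end{proof}

Let $\phi:A'_+\to A_+$ be a pointed map, and let $\lambda'$ be a partition of $A'$.
We say that $\phi$ is \emph{nondegenerate on $\lambda'$} if only singletons of $\lambda'$ meet $\phi^{-1}(*)$, and if the partition $\lambda$ of $A$ generated by the images of the blocks has the same rank as $\lambda'$.
In that case $\phi^*:H(\lambda)\to H(\lambda')$ is an isomorphism.
Identifying vertices defines a map $\cF^+_{\lambda'}\to\cF^+_\lambda$, and adding conductances defines a map $\cN^+_{\lambda'}\to\cN^+_\lambda$.
These maps commute with $K$, because the energy form of the glued forest is $Q\circ\phi^*$.
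If the first condition holds but the rank drops, then identifying vertices creates a cycle.

\subsection{The coefficients attached to an embedding}

Fix a connection on $TN$, and consider maps from graphs to $N$ that are smooth on each edge.
For an $A$-graph $G$ and a map $f:G\to N$, parallel transport makes $f^*TN$ a local system on $G$.
Since $H^0(G,A;f^*TN)=0$, the spaces $H^1(G,A;f^*TN)$ form a vector bundle over $\Map(G,N)$.
Its rank is $n$ times the rank of $G$.

\begin{defi}
We let $\cT(G)$ be the parametrized spectrum over $N^A$ whose fiber at $x$ is the Thom spectrum of this bundle over the space of maps extending $x$.
For a partition $\lambda$ of $A$, let $\Delta_\lambda\subset N^A$ be the corresponding diagonal.
We let $\cT(\lambda)$ be the parametrized spectrum whose fiber at $x$ is the Thom spectrum of the normal bundle of $\Delta_\lambda$ over the homotopy fiber of $\Delta_\lambda\to N^A$ at $x$.
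\end{defi}

The following maps are induced by precomposition, so they are compatible with each other.

\begin{enumerate}[label={(T\arabic*)},nosep]
\item A morphism $G\to G'$ induces an equivalence $\cT(G')\to\cT(G)$.
\item If $G$ is obtained from an $A'$-graph $G'$ by identifying vertices along $A'\to A$, then $\cT(G)$ is the pullback of $\cT(G')$ along $N^A\to N^{A'}$.
\item If $G$ is a forest of type $\lambda$, the inclusion of the locally constant maps induces an equivalence $\cT(\lambda)\to\cT(G)$.
\end{enumerate}

\begin{defi}
For a based graph $\Gamma$, let $\cS_M(\Gamma)$ be the spectrum of sections of $\iota^*\cT(\widehat\Gamma)$ over $M^{h(\Gamma)}$, relative to the subspace where some coordinate lies in $\partial M$.
For a pointed space $L$, we set
\[ \cS^L_M(\Gamma)=\Map\bigl(L^{\wedge p(\Gamma)},\cS_M(\Gamma)\bigr). \]
We define $\cS_U$ and $\cS_U^L$ in the same way for $U\in\cU$.
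\end{defi}

By (T1) and (T2), restriction along the diagonals $M^{h(\Gamma)}\to M^{h(\Gamma')}$ and $L^{\wedge p(\Gamma)}\to L^{\wedge p(\Gamma')}$ makes these contravariant functors on $\sG_j(*)$.
Since morphisms induce isomorphisms on $H^1$, the space $\Fr(\Gamma)$ is also such a functor, with a commuting action of $O(j)$.

\section{Unstable derivatives from stable derivatives}\label{sec:chain}

Let $\Psi$ be a contravariant homotopy functor from finite pointed complexes to spectra, with $\Psi(*)\simeq0$.
The suspension square of $L$ induces a map $\Sigma\Psi(\Sigma L)\to\Psi(L)$, and we set
\[ \Psi^{\lin}=\lim_s\Sigma^s\Psi(S^s). \]
For $\Psi(L)=\Map(L^{\wedge c},D)$, this is $\Map(\colim_s\Sigma^{-s}S^{sc},D)$.
It is thus $D$ if $c=1$, and zero if $c\ge2$.

\begin{pro}\label{pro:chain}
Let $F$ be a space-valued functor such that $F(V)$ is $(\dim V-c)$-connected for some $c$.
Assume that $\Sigma^\infty\Omega^sF$ is approximable for all $s$.
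Then, for $j\ge1$, the unit of $\Omega^\infty\Sigma^\infty$ induces a natural $O(j)$-equivariant equivalence
\[ \Theta^{(j)}F\longrightarrow\bigl(L\mapsto\Theta^{(j)}\Sigma^\infty\Map_*(L,F)\bigr)^{\lin}. \]
\end{pro}

\begin{proof}
By (O2), one has $\Theta^{(j)}\Map_*(L,F)\simeq\Map(L,\Theta^{(j)}F)$.
The map in the statement is obtained by applying $(-)^{\lin}$ to
\begin{equation}\label{eq:unit}
\Theta^{(j)}\Map_*(L,F)\longrightarrow\Theta^{(j)}\Sigma^\infty\Map_*(L,F).
\end{equation}
To check that it is an equivalence, we may forget the action of $O(j)$.

The map $\Map_*(L,F)\to P_j\Map_*(L,F)$ is an approximation of order $j$.
Hence the fiber of~\eqref{eq:unit} has a finite filtration, natural in $L$, with quotients
\[ \Psi_r(L)=\Theta^{(j)}\mathbb{D}_r\Map_*(L,F),\qquad2\le r\le j. \]
It suffices to show that, for $t$ large enough and all $s$, the map $\Sigma^t\Psi_r(S^{s+t})\to\Psi_r(S^s)$ is null.

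Put $G=\Omega^{s+t}F$.
The map in question factors through the $j$-th derivative of the assembly map $S^t\wedge\mathbb{D}_rG\to\mathbb{D}_r(S^t\wedge G)$.
Let $\rho$ be the reduced permutation representation of $\Sigma_r$.
Up to suspension, this derivative is obtained from the equivariant map
\begin{equation}\label{eq:euler}
(S^0\subset S^{t\rho})\wedge\Theta^{(j)}\bigl(\Sigma^\infty G^{\wedge r}\bigr)
\end{equation}
by smashing with $\partial_r$ and taking homotopy orbits.

Since $\Sigma^\infty G$ is approximable, we may replace it by $T_j\Sigma^\infty G$ in~\eqref{eq:euler}.
The latter has a finite filtration with homogeneous quotients of positive degrees.
A smash product of homogeneous functors is homogeneous, and degrees add.
Filtering the $r$-th smash power by total degree therefore gives a $\Sigma_r$-equivariant equivalence
\[ \Theta^{(j)}\bigl(\Sigma^\infty G^{\wedge r}\bigr)\simeq\bigvee_{\substack{j_1+\dots+j_r=j\\ j_a\ge1}}O(j)_+\wedge_{O(j_1)\times\dots\times O(j_r)}\bigwedge_a\Theta^{(j_a)}\Sigma^\infty G. \]

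The right-hand side is the homology of an equivariant parametrized spectrum over the manifold $B$ of ordered orthogonal decompositions of $\R^j$ into $r$ nonzero subspaces.
The group $\Sigma_r$ acts freely on $B$, and $\dim B<j^2$.
For $t\ge j^2$, the vector bundle $B\times_{\Sigma_r}t\rho$ has rank greater than $\dim B$, so it has a nowhere vanishing section.
This section provides an equivariant nullhomotopy of~\eqref{eq:euler}.
\end{proof}

\section{The derivatives for unions of disks}\label{sec:discs}

In this section, we prove Theorem~\ref{thmA} for $U\in\cU$, naturally in $U$.
We first establish convergence.
We then compute the stable derivatives of the powers of $\cE_U$, extend the result to its loop spaces, and apply Proposition~\ref{pro:chain}.

\subsection{Convergence}

\begin{lmm}\label{lem:conv}
For all $U\in\cU$, $j\ge0$ and $V$, the map $\cE_U(V)\to T_j\cE_U(V)$ is $(j+1)(n-2+\dim V)$-connected.
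Moreover, $\cE_U(V)$ is $(n-2+\dim V)$-connected.
\end{lmm}

\begin{proof}
Suppose that $U$ has $k$ disks, and let $N^\circ$ be the interior of $N$.
Evaluation at the centers identifies $\cE_U(V)$ with the fiber of $\mathrm{Conf}_k(N^\circ\times V)\to(N^\circ\times V)^k$.
Forget the points one at a time.
The successive fibers are the fibers of the inclusions $(N^\circ\times V)\setminus P\to N^\circ\times V$, for finite subsets $P\subset N^\circ$.

Over $N^\circ$, the source is the fiberwise join of $N^\circ\setminus P$ with the unit sphere of $V$.
Such a fiber is therefore naturally equivalent to $Y\wedge S^V$, where $Y$ is the $(n-2)$-connected fiber of $N^\circ\setminus P\to N^\circ$.

The functor $V\mapsto P_j(Y\wedge S^V)$ is built by principal fibrations from homogeneous functors of degrees at most $j$, so it is polynomial of degree at most $j$.
By (O3), it is $T_j(Y\wedge S^V)$.
The estimate for the tower of the identity proves the claim for $Y\wedge S^V$.
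The lemma follows by induction on $k$, since $T_j$ preserves fiber sequences.
\end{proof}

\subsection{Powers of the embedding space as complements of arrangements}

Let $X_U(V)$ be the space of paths $(f_t)$ of immersions $U\to N\times V$ such that $f_0=\iota$, the map $f_1$ embeds the collar and each disk, and the image of each disk under $f_1$ misses that of the collar.
This space is contractible, pointed by the constant path, and contravariant in $U$.

Fix $U\in\cU$ and a finite pointed set $L$, and put $X=\Map_*(L,X_U)$.
Let $A$ be the set of pairs consisting of a disk of $U$ and an element of $L\setminus*$, called the \emph{color}.
We write $U_a$ for the disk underlying $a\in A$.
Let $P$ be the set of two-element monochromatic subsets of $A$, together with an extra element $*$.

For $e=\{a,b\}\in P$, let $Z_e\subset X$ be the closed subset where the final images of $U_a$ and $U_b$, for the path of their common color, intersect.
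We set $Z_*=\varnothing$.
Then $\Map_*(L,\cE_U)$ is the complement of $\bigcup_eZ_e$.
For $E\subset P$, put
\[ Z_E=\bigcap_{e\in E}Z_e\qquad\text{and}\qquad\cL(U,L,E)=\Sigma^\infty(X,X\setminus Z_E). \]
By excision and induction on $|P|$, the inclusion of the complement induces an equivalence
\begin{equation}\label{eq:tofib}
\Sigma^\infty_+\Map_*(L,\cE_U)\simeq\tofib_{E\subset P}\cL(U,L,E).
\end{equation}

Let us describe the naturality of this formula.
A morphism $(U',L')\to(U,L)$ consists of an inclusion and a pointed map.
It induces a pointed map $\phi:A'_+\to A_+$, where disks contained in the collar of $U$ go to the base point.
It also induces a map $\phi:P'\to P$, where a pair goes to $*$ unless its image consists of two distinct elements of $A$.

Under the restriction map $X\to X'$, the preimage of $Z'_e$ is contained in $Z_{\phi(e)}$.
In particular, it is empty when $\phi(e)=*$.
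Indeed, the two disks then lie in one embedded disk, or one of them lies in the collar, or their path is constant.

Thus $\cL$ is a contravariant functor on the category of triples $(U,L,E)$, where a morphism $(U',L',E')\to(U,L,E)$ is a morphism of pairs such that $E\subset\phi(E')$.
Since $\phi$ sends nonempty sets to nonempty sets, it induces a map on total fibers, and~\eqref{eq:tofib} is natural.
Concretely, we use the model
\begin{equation}\label{eq:model}
\tofib_{E\subset P}\cL(E)=\Map\bigl(E\mapsto[0,\infty]^{\wedge E},\ \cL\bigr),
\end{equation}
where $[0,\infty]$ is pointed at $\infty$.
Inclusions of subsets act by extension by zero, and $\phi$ acts by adding coordinates.

If $*\in E$, then $\cL(U,L,E)\simeq0$.
Otherwise, $E$ is a graph on $A$.
We denote by $\lambda(E)$ its partition into components, and we call the rank of $\lambda(E)$ the rank of the triple.

\begin{lmm}\label{lem:convex}
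The triples of rank $j$ form a convex subcategory.
For a morphism between two of them, $\phi$ is nondegenerate on $\lambda(E')$ and sends it to $\lambda(E)$.
\end{lmm}

\begin{proof}
Consider the linear map $\R A'\to\R A$ induced by $\phi$, with the base point sent to zero.
The image of the span of the vectors $a-b$, for $\{a,b\}\in E'$, contains the corresponding span for $E$.
Both spans have dimension $j$, so the map is an isomorphism between them.
No vector $a-b$ can then be sent to zero or to plus or minus a basis vector.
Hence $*\notin\phi(E')$, and the second claim follows.

If the morphism factors through a triple $(U'',L'',E'')$, then $E''$ cannot contain $*$ either.
Its rank lies between those of $E$ and $E'$.
\end{proof}

For a partition $\lambda$ of $A$, let $A_\lambda$ be the union of its nonsingleton blocks.
The parametrized spectrum $\cT(\lambda)$ is pulled back from $N^{A_\lambda}$.
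Let $\cD(U,L,\lambda)$ be its spectrum of sections over the contractible space $\prod_{a\in A_\lambda}U_a$.
It is bounded below, and it is contravariant for nondegenerate morphisms.

\begin{lmm}\label{lem:thom}
On the category of triples of rank $j$, there is a natural equivalence
\[ \cL(U,L,E)(V)\simeq\cD(U,L,\lambda)\wedge S^{V\otimes H(\lambda)},\qquad\lambda=\lambda(E). \]
\end{lmm}

\begin{proof}
Let $X^{\mathrm{map}}$ be the product, over $a\in A_\lambda$, of the spaces of paths of maps $U_a\to N^\circ\times V$ starting at $\iota$.
Let $X^{\mathrm{cst}}$ be the subspace where all the final maps are constant.
Define the closed subsets $Z_E$ of these spaces as before.
By Lemma~\ref{lem:convex}, the maps of pairs
\[ (X,X\setminus Z_E)\longrightarrow(X^{\mathrm{map}},X^{\mathrm{map}}\setminus Z_E)\longleftarrow(X^{\mathrm{cst}},X^{\mathrm{cst}}\setminus Z_E) \]
are strictly natural on the category of triples of rank $j$.

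Evaluation at the centers of the disks maps all three pairs compatibly to the analogous pair formed from paths of points.
Each evaluation is a weak equivalence of pairs.
Indeed, shrinking the collar and the disks at the end of the paths preserves all disjointness conditions.
In the case of $X$, the remaining data consist of paths of frames with prescribed starting points and of the paths for the disks outside $A_\lambda$, which form contractible spaces.
The two maps above are thus weak equivalences.

The final values define a fibration $X^{\mathrm{cst}}\to(N^\circ\times V)^{A_\lambda}$, and $Z_E$ is the preimage of the diagonal associated to $\lambda$.
By the tubular neighborhood theorem, $\Sigma^\infty(X^{\mathrm{cst}},X^{\mathrm{cst}}\setminus Z_E)$ is the homology of $X^{\mathrm{cst}}$ with coefficients in the pullback of $\cT(\lambda)\wedge S^{V\otimes H(\lambda)}$.

This identification is natural when it is made by deformation to the normal cone.
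That construction is functorial for transverse pullback squares of submanifolds.
Nondegeneracy says precisely that the map $(N^\circ\times V)^{A_\lambda}\to(N^\circ\times V)^{A'_{\lambda'}}$ is transverse to the diagonal of $\lambda'$, with preimage the diagonal of $\lambda$.

Finally, over $X^{\mathrm{cst}}\times\prod_aU_a$, the paths themselves give a natural homotopy between the two maps to $N^{A_\lambda}$, given by the final values and by $\iota$.
Since both factors are contractible, this identifies the homology of the first with the sections over the second.
\end{proof}

\subsection{From networks to graphs}

\begin{pro}\label{pro:finite}
Let $j\ge1$.
For $U\in\cU$ and a finite pointed set $L$, the functor $\Sigma^\infty\Map_*(L,\cE_U)$ is approximable.
There is an $O(j)$-equivariant equivalence, natural in $U$ and $L$,
\begin{equation}\label{eq:stable}
\Theta^{(j)}\Sigma^\infty\Map_*(L,\cE_U)\simeq\int_{\sG_j(*)}\cS_U^L\wedge\Fr_+.
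\end{equation}
\end{pro}

\begin{proof}
By~\eqref{eq:tofib} and Lemma~\ref{lem:thom}, our functor is, up to a constant summand, a finite limit of homogeneous functors with bounded below derivatives.
It is therefore approximable.

\emph{Networks.}
The diagram $\Theta^{(j)}\cL$ vanishes outside the triples of rank $j$.
By Lemmas~\ref{lem:convex} and~\ref{lem:thom}, it is the extension by zero of
\[ (U,L,E)\longmapsto\cD_{\lambda(E)},\qquad\text{where }\cD_\lambda=\cD(U,L,\lambda)\wedge\Fr(H(\lambda))_+. \]
Insert this in~\eqref{eq:model}, and regard a point of $[0,\infty]^{\wedge E}$ as a network with support in $E$.
A natural transformation then consists of a value in $\cD_\lambda$ for each network of type $\lambda$ and rank $j$.
These values must vanish when a conductance becomes infinite or when the rank drops.
We obtain
\begin{equation}\label{eq:networks}
\Theta^{(j)}\Sigma^\infty\Map_*(L,\cE_U)\simeq\prod_\lambda\Map(\cN_\lambda^+,\cD_\lambda),
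\end{equation}
where $\lambda$ ranges over the partitions of $A$ of rank $j$ with monochromatic blocks.
A morphism $(U',L')\to(U,L)$ acts on the factor of $\lambda'$ by adding conductances if it is nondegenerate on $\lambda'$, and by zero otherwise.

\emph{Forests.}
By Lemma~\ref{lem:kron} and the discussion following it, the Kron reduction gives a natural equivalence from~\eqref{eq:networks} to $\prod_\lambda\Map(\cF^+_\lambda,\cD_\lambda)$.

\emph{Graphs.}
The collar of $U$ retracts onto $\partial M$.
Hence $\cS_U^L(\Gamma)$ is a product indexed by the ways of labeling the hairs of $\Gamma$ by disks and its pieces by colors.
Equivalently, it is indexed by the $A$-graphs $G$ over $\Gamma$ whose components are monochromatic.
By (T2), restriction along a diagonal identifies the factor of $G$ with the sections of $\cT(G)$ over the product of the disks $U_a$ for which $a$ is not isolated.
By (T1), these factors form a functor of $G$ that inverts all morphisms.

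The factors indexed by forests form a subfunctor of $\cS_U^L$, naturally in $U$ and $L$, because identifying vertices cannot destroy a cycle.
By~\eqref{eq:labels} and Lemma~\ref{lem:cycles}, its inclusion becomes an equivalence after applying $\int(-\wedge\Fr_+)$.

By (T3), the factor of a forest of type $\lambda$, smashed with $\Fr_+$, is naturally equivalent to $\cD_\lambda$.
The graph cohomology of the subfunctor is thus $\prod_\lambda\Map(\cF^+_\lambda,\cD_\lambda)$.
Morphisms act on it as above, since a degenerate morphism either sends a label to the base point or creates a cycle.
\end{proof}

\subsection{From graphs to connected graphs}

\begin{pro}\label{pro:loops}
Proposition~\ref{pro:finite} holds for every finite pointed simplicial set $L$, naturally in $U$ and in simplicial maps.
\end{pro}

\begin{proof}
Let $d$ be the dimension of $L$, and let $Y$ be a $\kappa$-connected pointed space with $\kappa\ge\max(d,1)$.
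Then $\Sigma^\infty\Map_*(|L|,Y)\simeq\Tot\Sigma^\infty\Map_*(L_\bullet,Y)$, by the convergence theorem of~\cite{Bou}.

The $t$-th layer of the totalization is a wedge of spectra $\Sigma^{-t}\Sigma^\infty Y^{\wedge R}$.
It is indexed by the nonempty sets $R\subset L_t\setminus*$ that are not contained in the image of any one degeneracy.
Each simplex lies outside the image of at most $d$ degeneracies, so $d\,|R|\ge t$.
For $t>jd$, the layer is therefore $((j+1)(\kappa+1-d)-1)$-connected.

Take $Y=\cE_U(V)$ and use Lemma~\ref{lem:conv}.
The map to $\Tot_t$ is an approximation of order $j$ as soon as $t\ge jd$.
Since $\Tot_t$ is a finite limit, it follows that $\Sigma^\infty\Map_*(|L|,\cE_U)$ is approximable and that $\Theta^{(j)}$ commutes with the totalization.
The right-hand side of~\eqref{eq:stable} also sends the realization of $L$ to a totalization, because smash powers commute with realization.
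\end{proof}

\begin{cor}\label{cor:discs}
For $U\in\cU$, there is a natural $O(j)$-equivariant equivalence $\Theta^{(j)}\cE_U\simeq\int_{\sH_j}\cS_U\wedge\Fr_+$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:conv} and Proposition~\ref{pro:loops}, we may apply Proposition~\ref{pro:chain} to $\cE_U$.
Suspension squares can be realized simplicially.
The derivative is thus obtained by applying $(-)^{\lin}$ to the right-hand side of~\eqref{eq:stable}.

This operation commutes with $\int$ and with smashing with $\Fr_+$.
It sends $L\mapsto\Map(L^{\wedge p(\Gamma)},\cS_U(\Gamma))$ to $\cS_U(\Gamma)$ if $\Gamma$ has one piece, and to zero otherwise.
The result is the extension by zero of $\cS_U|_{\sH_j}$.
\end{proof}

\section{The derivatives for general manifolds}\label{sec:global}

In this section, we show that the orthogonal tower commutes with the limit over $\cU$, and we deduce the theorems of the introduction.

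\subsection{The orthogonal tower of the embedding space}

\begin{pro}\label{pro:descent}
For every $j$, the map $T_j\cE_M\to\lim_{\cU}T_j\cE_U$ is an equivalence.
\end{pro}

\begin{proof}
Let $k\ge\max(j+1,2)$, and consider the maps
\[ \cE_M\longrightarrow\lim_{\cU_k}\cE_U\longrightarrow\lim_{\cU_k}T_j\cE_U. \]
The first is an approximation of order $j$ by (E1).
So is the second, by Lemma~\ref{lem:conv} and (E2).
The last functor is polynomial of degree at most $j$, so it is $T_j\cE_M$ by (O3).
We conclude by taking the limit over $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Proposition~\ref{pro:descent}, (O2) and Corollary~\ref{cor:discs}, we have
\[ \Theta^{(j)}\cE_M\simeq\lim_{\cU}\Theta^{(j)}\cE_U\simeq\int_{\sH_j}\bigl(\lim_{\cU}\cS_U\bigr)\wedge\Fr_+. \]
The spectrum $\cS_U(\Gamma)$ is the total fiber of a cube of section spectra over the spaces $U^i\times(\partial M)^{|h(\Gamma)|-i}$.
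Hence $\lim_{\cU}\cS_U\simeq\cS_M$ by (E3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Put $X_j=T_j\cE_M(0)$.
Proposition~\ref{pro:descent} and Lemma~\ref{lem:conv} show that $T_0\cE_M\simeq*$.
The fiber sequences are then given by (O1) and Theorem~\ref{thmA}.

(a) We use the filtration~\eqref{eq:cells}.
By Lemma~\ref{lem:faithful}, $\Fr(\Gamma)$ is equivalent to a finite free $\Aut(\Gamma)$-complex.
The norm map therefore identifies the homotopy fixed points in~\eqref{eq:cells} with homotopy orbits.
Since $\Fr(\Gamma)_{hO(j)}$ is contractible, taking homotopy orbits for $O(j)$ gives the stated quotients.

If $\Gamma$ has $h$ hairs, then $\cS_M(\Gamma)$ has no homotopy below degree $nj-mh$.
By~\eqref{eq:count}, the quotient associated to $\Gamma$ has no homotopy below degree
\begin{equation}\label{eq:bottom}
nj-mh-|E(\Gamma)|\ \ge\ j(n-3)-(m-1)h\ \ge\ d_j.
\end{equation}

(b) By Proposition~\ref{pro:descent} and Lemma~\ref{lem:conv}, where we use $n\ge3$,
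\[ \lim_jX_j\simeq\lim_{\cU}\lim_jT_j\cE_U(0)\simeq\lim_{\cU}\cE_U(0). \]

(c) By (b) and (E1), the map $\Ebar(M,N)\to\lim_jX_j$ is an equivalence.
By (a), the map $X_i\to X_{i-1}$ is $d_i$-connected, and $d_i$ is strictly increasing.
\end{proof}

\begin{expl}
There are two hairy graphs of complexity one: a chord, and a loop attached to one hair.
Collapsing the hair of the second graph gives the first, and the induced map on $\cS_M$ is restriction to the diagonal.
Thus $\HG_1$ is formed from the sections over $M\times M$, vanishing on the diagonal and on the boundary, of the suspension spectrum of the space of paths in $N$ twisted by $TN-\R$.
Taking homotopy orbits for the symmetry of the chord gives the Poincar\'e dual form of Dax's bordism spectrum.
\end{expl}

\subsection{String links}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Choose the flat connection on $D^n$.
The spaces of maps from graphs to $D^n$ are contractible, so
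\[ \cS_M(\Gamma)\simeq\Map\bigl(Y^{\wedge h(\Gamma)},\Sigma^\infty S^{\R^n\otimes H^1(\Gamma)}\bigr),\qquad Y=M/\partial M=S^{m_1}\vee\dots\vee S^{m_k}. \]
The smash power splits according to the colors of the hairs.
Part (a) then follows from Theorem~\ref{thmB}(a).

The lowest homotopy group of $B\Aut(\Gamma)^{\xi_\Gamma}$ lies in degree $\dim\xi_\Gamma$.
It is the group of coinvariants of the orientation character of $\xi_\Gamma$, and it accounts for all the rational homotopy.
The faces of $\square_\Gamma$ correspond to edge collapses.
Hence, between graphs with the same hairs, the connecting maps of the filtration act on these groups by the sum over all ways of splitting an internal vertex.
This is the differential of the colored hairy graph complex, in the version that allows loops and multiple edges.

(b) Forgetting bases gives a map from $\HG_j$ to $\int_{\sH_j}\cS_M\otimes\Q$.
On filtration quotients it is a norm map, so it is a rational equivalence.
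The reduced rational cochains of $Y$ are equivalent to their cohomology with the zero product.
Thus the morphisms that collapse a hair act by zero on $\cS_M\otimes\Q$, coherently, and the graph cohomology splits according to the number of hairs of each color.
In each summand, the degree $\dim\xi_\Gamma$ is determined by the number of edges.
The spectral sequence of the filtration therefore reduces to the complex just described.

(c) The graphs with $j+1$ hairs are the trees, and they are closed under collapses in $\sH_j$.
By~\eqref{eq:bottom}, the other graphs contribute nothing below degree $d_j+m-1>d_j$.
Hence $\pi_{d_j}\HG_j$ may be computed from trees alone.

A tree with $2j-1-i$ edges contributes in degrees at least $d_j+i$.
The group is thus the cokernel of the connecting map from trees with one four-valent vertex to unitrivalent trees.
Splitting the four-valent vertex in the three possible ways gives the IHX relation.
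\end{proof}

\begin{expl}
Take $k=1$ and $j=2$.
The only unitrivalent tree is the tripod, and a transposition of its hairs acts on its orientation by $(-1)^{n+m+1}$.
Hence $\pi_{2n-3m-3}\HG_2$ is $\Z$ if $n-m$ is odd and $\Z/2$ if $n-m$ is even.
When $2n=3m+3$, this is the dichotomy found by Haefliger~\cite{Hae66} for the first groups of knotted spheres.
The second case is invisible to the rational graph complex.
\end{expl}

\begin{thebibliography}{FTW20}

\bibitem[Aro09]{Aro} G.~Arone, \emph{Derivatives of embedding functors I: the stable case}, J. Topol. 2 (2009).

\bibitem[AT15]{AT} G.~Arone and V.~Turchin, \emph{Graph-complexes computing the rational homotopy of high dimensional analogues of spaces of long knots}, Ann. Inst. Fourier 65 (2015).

\bibitem[BR20]{BR} M.~Behrens and C.~Rezk, \emph{The Bousfield--Kuhn functor and topological Andr\'e--Quillen cohomology}, Invent. Math. 220 (2020).

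\bibitem[BH21]{BH} P.~Boavida de Brito and G.~Horel, \emph{Galois symmetries of knot spaces}, Compos. Math. 157 (2021).

\bibitem[Bou87]{Bou} A.~K. Bousfield, \emph{On the homology spectral sequence of a cosimplicial space}, Amer. J. Math. 109 (1987).

\bibitem[CDI19]{CDI} R.~Campos, J.~Ducoulombier, and N.~Idrissi, \emph{Boardman--Vogt resolutions and bar/cobar constructions of (co)operadic (co)bimodules}, arXiv:1911.09474.

\bibitem[Dax72]{Dax} J.-P. Dax, \emph{\'Etude homotopique des espaces de plongements}, Ann. Sci. \'Ecole Norm. Sup. 5 (1972).

\bibitem[FTW17]{FTW17} B.~Fresse, V.~Turchin, and T.~Willwacher, \emph{The rational homotopy of mapping spaces of $E_n$ operads}, arXiv:1703.06123.

\bibitem[FTW20]{FTW20} B.~Fresse, V.~Turchin, and T.~Willwacher, \emph{On the rational homotopy type of embedding spaces of manifolds in $\R^n$}, arXiv:2008.08146.

\bibitem[Goo03]{Goo} T.~Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. 7 (2003); see also \emph{Calculus II: Analytic functors}, $K$-Theory 5 (1992).

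\bibitem[GK15]{GK} T.~Goodwillie and J.~Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015).

\bibitem[GW99]{GW} T.~Goodwillie and M.~Weiss, \emph{Embeddings from the point of view of immersion theory II}, Geom. Topol. 3 (1999).

\bibitem[Hae63]{Hae} A.~Haefliger, \emph{Plongements diff\'erentiables dans le domaine stable}, Comment. Math. Helv. 37 (1962/63).

\bibitem[Hae66]{Hae66} A.~Haefliger, \emph{Differentiable embeddings of $S^n$ in $S^{n+q}$ for $q>2$}, Ann. of Math. 83 (1966).

\bibitem[Kon99]{Kon} M.~Kontsevich, \emph{Operads and motives in deformation quantization}, Lett. Math. Phys. 48 (1999).

\bibitem[Kos24]{Kos} D.~Kosanovi\'c, \emph{Embedding calculus and grope cobordism of knots}, Adv. Math. (2024), arXiv:2010.05120.

\bibitem[Kuh06]{Kuhn} N.~Kuhn, \emph{Localization of Andr\'e--Quillen--Goodwillie towers, and the periodic homology of infinite loopspaces}, Adv. Math. 201 (2006).

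\bibitem[LV14]{LV} P.~Lambrechts and I.~Voli\'c, \emph{Formality of the little $N$-disks operad}, Mem. Amer. Math. Soc. 230 (2014).

\bibitem[Lur17]{HA} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem[\v{S}W11]{SW} P.~\v{S}evera and T.~Willwacher, \emph{Equivalence of formalities of the little discs operad}, Duke Math. J. 160 (2011).

\bibitem[ST18]{ST} P.~A. Songhafouo Tsopm\'en\'e and V.~Turchin, \emph{Rational homology and homotopy of high-dimensional string links}, Forum Math. 30 (2018).

\bibitem[Wei95]{W95} M.~Weiss, \emph{Orthogonal calculus}, Trans. Amer. Math. Soc. 347 (1995); erratum, ibid. 350 (1998).

\bibitem[Wei99]{W99} M.~Weiss, \emph{Embeddings from the point of view of immersion theory I}, Geom. Topol. 3 (1999).

\end{thebibliography}

\end{document}
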